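\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage[british]{babel}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\QQ{\mathbb{Q}}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\bq{\mathbf{q}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand{\Mod}[1]{\;(\mathrm{mod}\,#1)}

\begin{document}
\title[Correlations of representation functions]
{Correlations of representation functions\\ without nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Matthiesen's asymptotic formula for linear
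correlations of representation functions of irreducible binary quadratic
forms. It uses no inverse theorem for the higher Gowers norms, no
nilsequences, no pseudorandom majorant and no $W$-trick, and it saves a
power in the error term.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $f$ be a primitive integral binary quadratic form of non-square
discriminant $D$, either positive definite or indefinite. Write
$\mathcal E_f\subset\mathrm{SL}_2(\Z)$ for its group of automorphs. The
global and local representation numbers of $f$ are
\begin{align*}
 r_f(n)&=|\{z\in\Z^2/\mathcal E_f: f(z)=n\}|,\\
 \rho_{f,n}(q)&=|\{z\in(\Z/q\Z)^2: f(z)\equiv n\Mod q\}|.
\end{align*}
Put
$$\kappa_f=\frac{2\pi}{\mathrm w(D)\sqrt{-D}}\quad(D<0),\qquad
  \kappa_f=\frac{\log\eps}{\sqrt D}\quad(D>0).$$
Here $\mathrm w(-3)=6$, $\mathrm w(-4)=4$ and $\mathrm w(D)=2$ for
$D<-4$. The fundamental unit $\eps=\frac12(u+v\sqrt D)$ is understood,
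as in \cite[\S2]{m-indefinite}, to come from the least positive solution
of $u^2-Dv^2=4$. We shall prove the following.

\begin{theorem}\label{thm:main}
Let $f_1,\dots,f_t$ be forms as above, and let
$\psi_1,\dots,\psi_t:\Z^d\to\Z$ be affine linear forms whose linear parts
$\dot\psi_i$ are non-zero and pairwise non-proportional. Let
$N\geq\max_i(1,|\psi_i(0)|)$, and let $K\subset[-N,N]^d$ be a convex body
on which $\psi_i\geq0$ for each definite $f_i$. Then
$$\sum_{n\in\Z^d\cap K}\ \prod_{i=1}^t r_{f_i}(\psi_i(n))
 =\beta_\infty\prod_p\beta_p+O(N^{d-\delta})$$
for some $\delta=\delta(d,t)>0$, where
$$\beta_\infty=\vol(K)\prod_{i=1}^t\kappa_{f_i},\qquad
 \beta_p=\lim_{m\to\infty}\E_{n\in(\Z/p^m\Z)^d}
 \prod_{i=1}^t\frac{\rho_{f_i,\psi_i(n)}(p^m)}{p^m}.$$
The implied constant depends only on the discriminants of the $f_i$ and
on the $\dot\psi_i$.
\end{theorem}

With error term $o(N^d)$ this is Matthiesen's theorem
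\cite[Theorem 1.1]{m-indefinite}. She had treated definite forms in
\cite{m-definite}, extending work of Heath-Brown \cite{hb} on four linear
forms, and the result underlies the work of Browning, Matthiesen and
Skorobogatov \cite{bms} on conic bundles. Her proof follows the method of
Green and Tao \cite{gt-linear}. After a $W$-trick and the construction of
a pseudorandom majorant, the inverse theorem of Green, Tao and Ziegler
\cite{gtz} reduces the problem to one about nilsequences, which is solved
by the equidistribution theory of \cite{gt-orbits}. Later work on norm
forms \cite{bm}, on multiplicative functions \cite{m-mult} and on divisor
functions in short intervals \cite{mstt} also rests on the inverse
theorem. We know of no earlier proof for general systems that avoids it,
or that saves a power of $N$. Our exponent $\delta$ is, however, very
small.

We subtract from $r_f$ its truncated singular series. The classical
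circle method shows that the difference is small in the $U^2$ norm, and
we pass from $U^k$ to $U^{k+1}$ directly. Composition with the principal
form turns the relevant sum over $r_f$ into a bilinear sum with a short
variable $m$. Fourier analysis then produces functions that oscillate
like $n\mapsto e(\theta n/m)$. Repeated use of the Cauchy--Schwarz
inequality in $m$ removes everything else, and the oscillation survives
because no iterated difference of $1/m$ vanishes. This leaves only major
arc frequencies $\theta$, and these are controlled by the $U^k$ norm.
All losses are polynomial, so the divisor bound can take the place of a
majorant.

Several of the ideas are borrowed. Passing from one Gowers norm to the
next lower one by showing that frequencies are major arc is the degree
lowering strategy of Peluse \cite{peluse} and Peluse and Prendiville
\cite{pp}. Creating a bilinear sum by inserting a small prime factor goes
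back to Daboussi and K\'atai \cite{katai}. Frantzikinakis and Host
\cite{fh} combined this device with the inverse theorem to show that
$U^2$-uniform bounded multiplicative functions are uniform of every
order. Lemma \ref{lem:cs} is an instance of Bergelson's PET induction
\cite{bergelson}; for scalar weights see \cite{fhk} and
\cite[Theorem 4.2]{teravainen}. The steps that we believe to be new are
Lemma \ref{lem:minor} and Proposition \ref{prop:bilinear}. We quote only
classical facts on binary forms, the prime ideal theorem, Weyl's
inequality for quadratic polynomials, and the basic properties of the
Gowers norms listed below.

\subsection*{Notation}
Throughout, $N$ is a large integer, $[X]=\Z\cap[1,X]$, and $m\sim P$
means $P<m\leq2P$. We write $e(\theta)=e^{2\pi i\theta}$, $\|\theta\|$ for
the distance to $\Z$, and $\mathcal C$ for complex conjugation. For
finitely supported $F:\Z\to\CC$, $h\in\Z^k$ and $X\geq1$, let
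$\widehat F(\theta)=\sum_xF(x)e(-\theta x)$ and
$$\Delta_hF(x)=\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}F(x+\omega\cdot h),
\qquad
\|F\|_{U^k(X)}^{2^k}=\frac1{X^{k+1}}\sum_{x,h}\Delta_hF(x).$$
For $k\geq2$ this is a norm, invariant under translation, reflection and
multiplication by $e(\theta x)$. It is $O(1)$ if $F$ is $1$-bounded and
supported on an interval of length $O(X)$. The Gowers--Cauchy--Schwarz
inequality states that
\begin{equation}\label{eq:gcs}
 \frac1{X^{k+1}}\Big|\sum_{x,h}\prod_{\omega}F_\omega(x+\omega\cdot h)\Big|
 \leq\prod_\omega\|F_\omega\|_{U^k(X)};
\end{equation}
see \cite[Appendix B]{gt-linear}. Implied constants may depend on $k$,
on the $\dot\psi_i$ and on the quadratic forms. As class numbers are
finite, the last dependence is only on the discriminants in Theorem
\ref{thm:main}. Exponents never depend on the coefficients of any form.

\section{Representation by binary forms}\label{s:forms}
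Let $f(x,y)=ax^2+bxy+cy^2$, and note that $a\neq0$. Multiplication of
$2ax+(b+\sqrt D)y$ by $u+v\sqrt D$ acts on $z=(x,y)$ through the matrix
$$T_{u,v}=\begin{pmatrix}u-bv&-2cv\\2av&u+bv\end{pmatrix}.$$
These matrices commute, and
$$\det T_{u,v}=u^2-Dv^2,\qquad f(T_{u,v}z)=(u^2-Dv^2)f(z).$$
We recall the following from the proof of Dirichlet's class number
formula (cf.~\cite[Chapter 6]{davenport}). The group $\mathcal E_f$
consists of the $T_{u/2,v/2}$ with $u,v\in\Z$ and $u^2-Dv^2=4$. Its action
on $\{z\in\R^2:0<f(z)\leq X\}$ has a fundamental domain
$K_0(X)=\sqrt X K_0(1)$ of area $\kappa_fX$, which is a bounded region
enclosed by two line segments and an arc of a conic. Thus
$K_0(N)\cap\Z^2$ is a disjoint union of $O(\sqrt N)$ horizontal intervals,
each of length $O(\sqrt N)$, which we call \emph{rows}.

If $f(x,y)=n\neq0$, then $2ax+(b+\sqrt D)y$ generates an ideal of norm
$4|an|$ in $\QQ(\sqrt D)$. Each ideal arises from $O(1)$ orbits, since
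$\mathcal E_f$ has finite index in the unit group. Hence
\begin{equation}\label{eq:divisor}
 r_f(n)\ll\tau(|n|)\qquad(n\neq0).
\end{equation}

For large $P$, let $\mathcal P$ be the set of primes $p\sim P$ of the form
$u^2-Dv^2$ with $u,v\in\Z$. Then
\begin{equation}\label{eq:primes}
 |\mathcal P|\gg P/\log P.
\end{equation}
Indeed, the prime ideals of $\QQ(\sqrt D)$, ordered by norm, are
equidistributed among the narrow ray classes to any fixed modulus
\cite{landau}, and we take the principal class modulo the conductor of
$\Z[\sqrt D]$.

For each $p\in\mathcal P$ fix such $u,v$ and put $\Gamma_p=T_{u,v}\Z^2$.
This lattice has index $p$, and it omits $(1,0)$ because $p\nmid a$. It
therefore meets each line $\Z\times\{y\}$ in one residue class modulo $p$.
Since $T_{u,v}$ commutes with $\mathcal E_f$, it maps the orbits in $\Z^2$
bijectively to those in $\Gamma_p$. For every function $\phi$ we thus have
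\begin{equation}\label{eq:dilate}
 \sum_{z\in K_0(N)\cap\Gamma_p}\phi(f(z))=\sum_{n\in[N/p]}r_f(n)\phi(pn).
\end{equation}

\section{The major arc approximation}
For $\lambda\in\QQ/\Z$ of exact denominator $q$, let
$S(\lambda)=\E_{z\in(\Z/q\Z)^2}e(\lambda f(z))$. Define
$$A_q(n)=\sum_{\lambda\text{ of denominator }q}S(\lambda)e(-\lambda n),
\qquad \tilde r_{f,Q}(n)=\kappa_f\sum_{q\leq Q}A_q(n).$$
By orthogonality,
\begin{equation}\label{eq:rho}
 \sum_{q'\mid q}A_{q'}(n)=\rho_{f,n}(q)/q,
\end{equation}
so $A_q(n)$ is real and multiplicative in $q$. The Hessian matrix of $f$
has at most $|D|$ null vectors modulo $q$, so squaring out gives
$|S(\lambda)|^2\leq|D|/q^2$. In particular $A_q(n)\ll1$, and the
coefficients of the trigonometric polynomial $\tilde r_{f,Q}$ have
absolute sum $O(Q)$.

If $p\nmid2D$, then diagonalising $f$ and evaluating the two Gauss sums
gives
\begin{equation}\label{eq:good}
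 A_{p^j}(n)=\Big(\frac Dp\Big)^j
 \Big(1_{p^j\mid n}-\frac1p1_{p^{j-1}\mid n}\Big)\qquad(j\geq1).
\end{equation}
For every prime $p$ we have
\begin{equation}\label{eq:bad}
 A_{p^j}(n)=0\qquad\text{if }j\geq4\text{ and }p^{j-3}\nmid n.
\end{equation}
To see this, note that each member of the class $n\Mod{p^{j-1}}$ is then
$n$ times the square of a $p$-adic unit. So $A_{p^j}$ is constant on this
class by \eqref{eq:rho}, while it has mean zero there by definition. From
\eqref{eq:good} and \eqref{eq:bad} we get
\begin{equation}\label{eq:modelbound}
 \tilde r_{f,Q}(n)\ll\prod_{p\leq Q}\sum_{j\geq0}|A_{p^j}(n)|
 \ll\tau(|n|)\log 2Q\qquad(n\neq0).
\end{equation}

Now let $f_i$ and $\psi_i$ be as in Theorem \ref{thm:main}, and let
$A^{(i)}_q$ be attached to $f_i$. For $\bq=(q_1,\dots,q_t)$ with least
common multiple $L(\bq)$, put
$$\sigma(\bq)=\E_{n\in(\Z/L(\bq)\Z)^d}\prod_{i=1}^tA^{(i)}_{q_i}(\psi_i(n)).$$
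If $K$ is convex of diameter $O(X)$, then tiling by cubes of side
$L(\bq)$ gives
\begin{equation}\label{eq:tiling}
 \sum_{n\in\Z^d\cap K}\prod_{i=1}^tA^{(i)}_{q_i}(\psi_i(n))
 =\sigma(\bq)\vol(K)+O(L(\bq)X^{d-1}).
\end{equation}

\begin{lemma}\label{lem:series}
We have $\sum_\bq L(\bq)^{1/2}|\sigma(\bq)|\ll1$ and
$\sum_\bq\sigma(\bq)=\prod_p\beta_p$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem both series are Euler products.
Consider one of the at most $(j+1)^t$ tuples with $L(\bq)=p^j$, where
$j\geq1$. Suppose first that $p$ is large, so that \eqref{eq:good} holds
for each $f_i$ and the $\dot\psi_i$ are non-zero and pairwise independent
modulo $p$. If exactly one $q_i$ equals $p^j$, then averaging over the
shifts of $n$ by $p^{j-1}\Z^d$ shows that $\sigma(\bq)=0$. If two of them
do, then the corresponding pair of forms is equidistributed modulo $p^j$,
and $|\sigma(\bq)|\leq(2p^{-j})^2$. The Euler factor of the first series
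is therefore $1+O(p^{-3/2})$. For each of the $O(1)$ remaining primes,
\eqref{eq:bad} gives $\sigma(\bq)\ll p^{-j}$, and the factor is $O(1)$.
Finally, the Euler factor of the second series is $\beta_p$ by
\eqref{eq:rho}.
\end{proof}

The forms $x+\omega\cdot h$ in the definition of the $U^k$ norm are
pairwise non-proportional. Applying \eqref{eq:tiling} and Lemma
\ref{lem:series} to them, we obtain
\begin{equation}\label{eq:tail}
 \Big\|1_I\sum_{P<q\leq Q}\gamma_qA_q\Big\|_{U^k(X)}^{2^k}
 \ll P^{-1/2}+Q^{2^{k+1}}X^{-1}
\end{equation}
for every interval $I$ of length $O(X)$ and all $\gamma_q\in[-1,1]$.

\begin{lemma}\label{lem:u2}
Let $1\leq Q\leq N^{1/10}$ and $g=(r_f-\tilde r_{f,Q})1_{[N]}$. Then
$\|g\|_{U^2(N)}\leq N^{o(1)}Q^{-1/2}$.
\end{lemma}

\begin{proof}
We have $\|g\|_{U^2(N)}^4=N^{-3}\int_0^1|\widehat g|^4$, and
$\int_0^1|\widehat g|^2\leq N^{1+o(1)}$ by \eqref{eq:divisor} and
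\eqref{eq:modelbound}. So it suffices to show that
$|\sum_ng(n)e(\alpha n)|\leq N^{1+o(1)}/Q$ for all $\alpha$.

Suppose that $\|\alpha-\lambda\|\leq Q^2/N$ for some $\lambda$ of
denominator $q\leq Q^2$, and let $X\leq N$. Tiling $K_0(X)$ by squares of
side $q$, and summing geometric series, we find respectively
\begin{align*}
 \sum_{n\in[X]}r_f(n)e(\lambda n)&=\kappa_fS(\lambda)X+O(Q^2\sqrt N),\\
 \sum_{n\in[X]}\tilde r_{f,Q}(n)e(\lambda n)
   &=1_{q\leq Q}\,\kappa_fS(\lambda)X+O(Q^4).
\end{align*}
As $S(\lambda)\ll1/q$, partial summation gives
$$\sum_ng(n)e(\alpha n)\ll N/Q+Q^4\sqrt N\ll N/Q.$$

For any other $\alpha$, the contribution of $\tilde r_{f,Q}$ is
$O(Q\cdot N/Q^2)$. Dirichlet's theorem gives a reduced fraction $u/v$ with
$v\leq N/Q^2$ and $|a\alpha-u/v|\leq Q^2/(vN)$, and necessarily
$|a|v>Q^2$. Weyl's inequality \cite[Lemma 2.4]{vaughan} bounds the sum of
$e(\alpha f(x,y))$ over any row by
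$$N^{o(1)}(N/v+\sqrt N+v)^{1/2}\leq N^{1/2+o(1)}/Q.$$
Summing over the rows completes the proof.
\end{proof}

\section{The non-correlation estimate}
This section makes no reference to quadratic forms. We begin with a lemma
that removes bounded functions from a weighted average.

\begin{lemma}\label{lem:cs}
For each $R\geq1$ there is $s=s(R)\geq1$ with the following property. Let
$Z$ be a finite abelian group, let $F_1,\dots,F_R:Z\to\CC$ be $1$-bounded,
and let $p_i(x)=x^2u_i+xv_i$ with $u_i,v_i\in Z$. Suppose that
$W:\Z\times Z\to\CC$ vanishes for $x$ outside an interval of length
$O(X)$, where $X\geq1$, and put
$$\Lambda=\frac1X\sum_x\E_{z\in Z}W(x,z)\prod_{i=1}^RF_i(z+p_i(x)).$$
Then there are elements $y_\omega=y_\omega(x,l)\in Z$ such that
\begin{equation}\label{eq:cs1}
 |\Lambda|^{2^s}\ll_R\frac1{X^{s+1}}\sum_{l\in\Z^s}
 \Big|\sum_x\E_z\prod_{\omega\in\{0,1\}^s}
 \mathcal C^{|\omega|}W(x+\omega\cdot l,z+y_\omega)\Big|.
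\end{equation}
In particular, if $W$ does not depend on $z$, then
\begin{equation}\label{eq:cs2}
 \Lambda\ll_R\|W\|_{U^{s+1}(X)}.
\end{equation}
\end{lemma}

\begin{proof}
Replace $z$ by $z-p_1(x)$ and remove $F_1(z)$ by the Cauchy--Schwarz
inequality in $z$. This gives
$|\Lambda|^2\leq X^{-1}\sum_{l\ll X}|\Lambda_l|$, where $\Lambda_l$ has
the weight
$$W(x,z-p_1(x))\,\overline{W(x+l,z-p_1(x+l))}$$
and, for each $i\geq2$, the two factors
$$F_i(z+(p_i-p_1)(x)),\qquad\overline{F_i(z+(p_i-p_1)(x+l))}.$$
After absorbing constant terms into the functions, $\Lambda_l$ has the
same shape as $\Lambda$. Both polynomials here have $x^2$-coefficient
$u_i-u_1$. If $u_i=u_1$, they differ by a constant, and the two factors
merge into one.

Suppose that the factors are arranged in blocks, with $u_i$ constant on
each block. The step above shortens the first block by one and doubles
the length of the others. Start with $R$ blocks of length one. The first
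$j$ blocks are then exhausted after $s(j)$ steps, where $s(0)=0$ and
$s(j+1)=s(j)+2^{s(j)}$. After $s(R)$ steps only the weight remains.
Combining the steps by Cauchy--Schwarz in the variables $l$ gives
\eqref{eq:cs1}, and one further application in $l$ gives \eqref{eq:cs2}.
\end{proof}

For the rest of the section, let $k\geq2$ and $2\leq P\leq N$, and let
$G:\Z\to[-1,1]$ be supported on $[N]$. Write $M=N/P$ and
$G_{m,j}(x)=G(mx+j)$. With $s=s(2^{k-1})$ and $C=2^s+1$, define the major
arcs
$$\mathfrak M=\{\theta\in\R/\Z:\|q\theta\|\leq P^C/N
\text{ for some }q\in[P^C]\}.$$
They have measure at most $2P^{2C}/N$. The next lemma is the heart of the
proof.

\begin{lemma}\label{lem:minor}
For all $h\in\Z^{k-1}$ and $\theta\notin\mathfrak M$,
$$\frac1N\,\E_{m\sim P}\sum_{j=0}^{m-1}
 \big|\widehat{\Delta_hG_{m,j}}(\theta)\big|\ll P^{-1/2^s}.$$
\end{lemma}

\begin{proof}
We may assume that $P$ is large, and that each $|h_i|\leq M$, as otherwise
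the sum vanishes. For $0\leq j<m$ put
$W_m(mx+j)=\zeta_{m,j}e(-\theta x)$, choosing the unimodular constants
$\zeta_{m,j}$ so that
$$\sum_{j=0}^{m-1}\big|\widehat{\Delta_hG_{m,j}}(\theta)\big|
 =\sum_{n\in[N]}W_m(n)\prod_{\omega\in\{0,1\}^{k-1}}G(n+m\,\omega\cdot h).$$
All we need to know about $W_m$ is that
\begin{equation}\label{eq:eigen}
 |W_m(n)|=1,\qquad W_m(n+m)=e(-\theta)W_m(n).
\end{equation}
The sum over $n$ is unchanged if we regard $[N]$ as a subset of
$Z=\Z/2kN\Z$. Apply \eqref{eq:cs1} with $X=P$ and
$W(m,n)=1_{m\sim P}1_{[N]}(n)W_m(n)$. The terms in which some $l_i$ is
zero contribute $O(1/P)$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
 \sum_{n\in Z}\prod_{\omega\in\{0,1\}^s}
 \mathcal C^{|\omega|}W(m_\omega,n+y_\omega)\ll N/P
\end{equation}
for arbitrary $y_\omega\in Z$, whenever $l_1\cdots l_s\neq0$ and each
$m_\omega=m+\omega\cdot l$ lies in $(P,2P]$.

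Let $L=\prod_\omega m_\omega\ll P^{C-1}$ and consider the integer
$$q=L\sum_\omega\frac{(-1)^{|\omega|}}{m_\omega}
  =L\,s!\,l_1\cdots l_s\int_{[0,1]^s}\frac{du}{(m+u\cdot l)^{s+1}}.$$
The first expression shows that $|q|\leq P^C$, and the second that
$q\neq0$. Hence $\|q\theta\|>P^C/N$. Cut $Z$ into $O(1)$ intervals at the
points where some $n+y_\omega$ enters or leaves $[N]$. On each interval
the summand in \eqref{eq:goal} either vanishes or, by \eqref{eq:eigen},
is unimodular and is multiplied by $e(-q\theta)$ when $n$ increases by
$L$. Summing a geometric series in each class modulo $L$, we bound the sum
by $O(L/\|q\theta\|)=O(N/P)$.
\end{proof}

The dual function of $G$ for the $U^{k+1}$ norm is
\begin{align}
 \phi(n)&=\frac1{N^{k+1}}\sum_{h\in\Z^{k+1}}\ \prod_{0\neq\omega\in\{0,1\}^{k+1}}
 G(n+\omega\cdot h)\label{eq:dual1}\\
 &=\frac1{N^{k+1}}\sum_{|l|<N}\sum_{h\in\Z^k}G(n+l)
 \prod_{0\neq\omega\in\{0,1\}^k}\Delta_lG(n+\omega\cdot h).\label{eq:dual2}
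\end{align}
We show that if $G$ is small in the \emph{lower} norm $U^k$, then $\phi$
correlates neither with linear phases nor with bilinear sums.

\begin{proposition}\label{prop:bilinear}
For every $\alpha\in\R$,
\begin{equation}\label{eq:linear}
 \frac1N\sum_{n\in[N]}e(\alpha n)\phi(n)\ll\|G\|_{U^k(N)}\log N.
\end{equation}
For every $1$-bounded function $B$ supported on $[M]$,
\begin{equation}\label{eq:bilinear}
 \E_{m\sim P}\Big|\frac1M\sum_{x\in[N/m]}B(x)\phi(mx)\Big|
 \ll\big(P^{-1/2^{s+k}}+P^{C}\|G\|_{U^k(N)}\big)\log N.
\end{equation}
\end{proposition}

\begin{proof}
For $Y\leq N$ we have
$1_{[Y]}(x)=\int_0^1\widehat{1_{[Y]}}(\xi)e(\xi x)\,d\xi$ and
$|\widehat{1_{[Y]}}(\xi)|\leq\min(N,\|\xi\|^{-1})$. We may absorb
$e(\xi x)$ into $\alpha$ or $B$. It is thus enough to prove both bounds
without the factor $\log N$, with $n$ and $x$ running over $\Z$. The first
then follows by applying \eqref{eq:gcs} for each $l$ in \eqref{eq:dual2}.

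For the second, let $\Sigma_m=M^{-1}\sum_xB(x)\phi(mx)$. Insert
\eqref{eq:dual2} and write $h=mh'+j$ with $j\in\{0,\dots,m-1\}^k$. For
fixed $l$ and $j$, the sum over $x$ and $h'$ is
$O(M^{k+1}\|BG_{m,l}\|_{U^k(M)})$ by \eqref{eq:gcs}. Hence
$\Sigma_m\ll N^{-1}\sum_{|l|<N}\|BG_{m,l}\|_{U^k(M)}$, and H\"older's
inequality gives
$$|\Sigma_m|^{2^k}\ll\frac1{NM^{k+1}}\sum_{h\in\Z^{k-1}}\sum_{l\in\Z}
 \Big|\sum_x\Delta_hB(x)\,\Delta_hG_{m,l}(x)\Big|^2.$$
Now write $l=my+j$ with $0\leq j<m$, so that $G_{m,l}(x)=G_{m,j}(x+y)$.
Parseval's identity in $y$ yields
\begin{equation}\label{eq:parseval}
 \E_{m\sim P}|\Sigma_m|^{2^k}\ll\frac1{M^k}\sum_{h}\int_0^1
 \big|\widehat{\Delta_hB}(-\theta)\big|^2J(h,\theta)\,d\theta,
\end{equation}
where
$$J(h,\theta)=\frac1{NM}\,\E_{m\sim P}\sum_{j=0}^{m-1}
 \big|\widehat{\Delta_hG_{m,j}}(\theta)\big|^2.$$
Each Fourier transform here is $O(M)$, so Lemma \ref{lem:minor} gives
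$J(h,\theta)\ll P^{-1/2^s}$ for $\theta\notin\mathfrak M$. Since
$\sum_h\int_0^1|\widehat{\Delta_hB}|^2\ll M^k$, these $\theta$ contribute
$O(P^{-1/2^s})$ to \eqref{eq:parseval}.

On the major arcs we can afford to lose powers of $P$. For every $\xi$,
\begin{align*}
 \sum_{h\in\Z^{k-1}}\big|\widehat{\Delta_hG}(\xi)\big|^2
 &=\sum_{n,h,l}e(-\xi n)\Delta_hG(n)\cdot e(\xi(n+l))\Delta_hG(n+l)\\
 &\leq N^{k+1}\|G\|_{U^k(N)}^{2^k}
\end{align*}
by \eqref{eq:gcs}. Parseval's identity on $\Z/m\Z$ gives
$$\sum_{j=0}^{m-1}\big|\widehat{\Delta_hG_{m,j}}(\theta)\big|^2
 =\frac1m\sum_{j=0}^{m-1}
 \Big|\widehat{\Delta_{mh}G}\Big(\frac{\theta+j}m\Big)\Big|^2,$$
and therefore $\sum_hJ(h,\theta)\leq N^kM^{-1}\|G\|_{U^k(N)}^{2^k}$ for
all $\theta$. As $|\widehat{\Delta_hB}|\leq M$, the contribution of
$\mathfrak M$ to \eqref{eq:parseval} is at most
$$\frac{M^2}{M^k}\cdot\frac{2P^{2C}}N\cdot\frac{N^k}M\|G\|_{U^k(N)}^{2^k}
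 =2P^{2C+k-1}\|G\|_{U^k(N)}^{2^k}.$$
We finish by taking $2^k$-th roots, noting that $2C+k-1\leq2^kC$.
\end{proof}

\section{Gowers uniformity and proof of the theorem}

\begin{proposition}\label{prop:uniform}
Let $k\geq2$, $0<\eta\leq2^{-k-2}$ and $Q=N^\eta$. There is
$\delta=\delta(k,\eta)>0$ such that
$$\|(r_f-\tilde r_{f,Q})1_{[N]}\|_{U^k(N)}\ll N^{-\delta}.$$
\end{proposition}

\begin{proof}
The case $k=2$ is Lemma \ref{lem:u2}. Assume the result for $k$, and let
$\eta\leq2^{-k-3}$. Call a quantity \emph{negligible} if it is
$O(N^{-\delta'})$ for some $\delta'=\delta'(k,\eta)>0$. By
\eqref{eq:divisor} and \eqref{eq:modelbound} there is
$1\leq H\leq N^{o(1)}$ with $r_f+|\tilde r_{f,Q}|\leq H$ on $[N]$. Put
$G=H^{-1}(r_f-\tilde r_{f,Q})1_{[N]}$ and define $\phi$ by
\eqref{eq:dual1}. Let $P=N^\gamma$, where $\gamma\in(0,\eta)$ is
sufficiently small in terms of $k$ and $\eta$. By the inductive
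hypothesis, the right side of \eqref{eq:bilinear} is then negligible.

Writing $\langle F,\phi\rangle=N^{-1}\sum_{n\in[N]}F(n)\phi(n)$, we have
\begin{equation}\label{eq:three}
 H\|G\|_{U^{k+1}(N)}^{2^{k+1}}
 =\langle r_f,\phi\rangle-\langle\tilde r_{f,P},\phi\rangle
 -\langle\tilde r_{f,Q}-\tilde r_{f,P},\phi\rangle.
\end{equation}
It suffices to show that each term on the right is negligible. The third
is $O(\|(\tilde r_{f,Q}-\tilde r_{f,P})1_{[N]}\|_{U^{k+1}(N)})$ by
\eqref{eq:gcs}, and this is negligible by \eqref{eq:tail}. The second is
$O(P\|G\|_{U^k(N)}\log N)$ by \eqref{eq:linear}, and so is negligible too.

For the first term we use the lattices of Section \ref{s:forms}. Let
$\nu=\E_{p\in\mathcal P}\,p1_{\Gamma_p}$. By \eqref{eq:dilate},
\begin{equation}\label{eq:split}
\begin{split}
 \langle r_f,\phi\rangle
 ={}&\E_{p\in\mathcal P}\frac pN\sum_{n\in[N/p]}r_f(n)\phi(pn)\\
 &-\frac1N\sum_{z\in K_0(N)\cap\Z^2}(\nu(z)-1)\phi(f(z)).
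\end{split}
\end{equation}
In the first line we take absolute values and extend the average to all
$m\sim P$, which costs a factor $O(\log P)$ by \eqref{eq:primes}. The
result is negligible by \eqref{eq:bilinear} with $B=H^{-1}r_f1_{[M]}$.

We treat the second line one row $I\times\{y\}$ at a time. By the Chinese
remainder theorem there is an integer $x_0$ with $(x_0,y)\in\Gamma_p$ for
all $p\in\mathcal P$. Since $(\frac Dp)=1$ for these primes,
\eqref{eq:good} gives
$$W(x):=1_I(x)(\nu(x,y)-1)
 =1_I(x)\sum_{p\in\mathcal P}\frac p{|\mathcal P|}A_p(x-x_0).$$
Next, regard $G$ as a function on $\Z/(k+2)N\Z$, and let $Z$ be the
$(k+1)$-th power of this group. For $0\neq\omega\in\{0,1\}^{k+1}$ define
$F_\omega(h)=G(\omega\cdot h)$ on $Z$, and choose a standard basis vector
$e_\omega$ with $\omega\cdot e_\omega=1$. For $x\in I$, \eqref{eq:dual1}
becomes
$$\phi(f(x,y))=(k+2)^{k+1}\,\E_{h\in Z}\prod_{\omega\neq0}
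 F_\omega(h+f(x,y)e_\omega).$$
As $f(x,y)$ is quadratic in $x$, we may apply \eqref{eq:cs2}, followed by
\eqref{eq:tail} and \eqref{eq:primes}. For some $k'$ depending only on
$k$, this gives
\begin{align*}
 \frac1{\sqrt N}\sum_xW(x)\phi(f(x,y))&\ll\|W\|_{U^{k'}(\sqrt N)}\\
 &\ll\big(P^{-1/2}+P^{2^{k'+1}}N^{-1/2}\big)^{1/2^{k'}}\log P.
\end{align*}
This is negligible for small $\gamma$. There are $O(\sqrt N)$ rows, so the
second line of \eqref{eq:split} is negligible as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Enlarging $N$ by a constant factor, we may assume that it is a large
integer and that $|\psi_i|\leq N$ on $K$. We first derive the usual
generalised von Neumann inequality (cf.~\cite[Appendix C]{gt-linear}).
Let $k=s(t)+1$, let $g_1,\dots,g_t$ be $1$-bounded and supported on
$[-N,N]$, and let $1/N\leq\gamma\leq1$. We claim that
\begin{equation}\label{eq:gvn}
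 \frac1{N^d}\sum_{n\in\Z^d\cap K}\prod_{i=1}^tg_i(\psi_i(n))
 \ll\gamma+\gamma^{-d/2}\min_i\|g_i\|_{U^k(N)}.
\end{equation}
Say the minimum is attained at $i=1$. The sum is unchanged if we work in
$\FF=\Z/N'\Z$ for a prime $N'\sim4N$. Replace $1_K(n)$ by
$\E_{h\in[\gamma N]^d}1_K(n+h)$. By convexity this changes the left side
by $O(\gamma)$. By Cauchy--Schwarz and Parseval, the new cutoff is a
linear combination of characters $\chi$ of $\FF^d$ whose coefficients have
absolute sum $O(\gamma^{-d/2})$. So we need only show that
$$\E_{n\in\FF^d}\,\chi(n)\prod_ig_i(\psi_i(n))\ll\|g_1\|_{U^k(N)}.$$
Let $Z=\ker\dot\psi_1\subset\FF^d$, and write $n=n_0+z+xv$ with $z\in Z$,
where $\psi_1(n_0)=0$ and $\dot\psi_1(v)=1$. For $i\geq2$ the form
$\dot\psi_i$ does not vanish on $Z$, so
$\dot\psi_i(v)=\dot\psi_i(v_i)$ for some $v_i\in Z$. Thus
$g_i(\psi_i(n))$ is a function of $z+xv_i$. Now \eqref{eq:cs2}, with
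$F_1(z)=\chi(n_0+z)$, $p_1=0$ and $W(x)=g_1(x)\chi(xv)$, proves the claim.

Let $Q=N^\eta$ with $\eta=\min(2^{-k-2},1/(4t))$. Put $I_i=[N]$ if $f_i$ is
definite, and $I_i=[N]\cup-[N]$ otherwise. Both $r_{f_i}$ and
$\tilde r_{f_i,Q}$ are bounded by $N^{o(1)}$ on $I_i$. For indefinite $f$
we have $r_f(-n)=r_{-f}(n)$ and $\tilde r_{f,Q}(-n)=\tilde r_{-f,Q}(n)$.
Hence in both cases Proposition \ref{prop:uniform} gives
$$\|(r_{f_i}-\tilde r_{f_i,Q})1_{I_i}\|_{U^k(N)}\ll N^{-\delta(k,\eta)}.$$
If $n\in\Z^d\cap K$ and $\psi_i(n)\notin I_i$, then $\psi_i(n)=0$. There
are $O(N^{d-1})$ such points, and they contribute at most
$Q^tN^{d-1+o(1)}$ to the correlation of the $r_{f_i}$ or of the
$\tilde r_{f_i,Q}$. On the other points we replace $r_{f_i}$ by
$\tilde r_{f_i,Q}$ for one $i$ at a time, using \eqref{eq:gvn} with
$\gamma$ a small negative power of $N$. Up to an error $O(N^{d-\delta})$
with $\delta=\delta(d,t)>0$, the sum in the theorem therefore equals
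\begin{align*}
 \sum_{n\in\Z^d\cap K}\prod_{i=1}^t\tilde r_{f_i,Q}(\psi_i(n))
 &=\beta_\infty\sum_{q_1,\dots,q_t\leq Q}\sigma(\bq)+O(Q^{2t}N^{d-1})\\
 &=\beta_\infty\prod_p\beta_p+O(N^dQ^{-1/2}+N^{d-1/2}),
\end{align*}
by \eqref{eq:tiling} and Lemma \ref{lem:series}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bergelson} V.~Bergelson, \emph{Weakly mixing PET}, Ergodic Theory
Dynam. Systems \textbf{7} (1987), 337--349.

\bibitem{bm} T.~D.~Browning and L.~Matthiesen, \emph{Norm forms for
arbitrary number fields as products of linear polynomials}, Ann. Sci.
\'Ec. Norm. Sup\'er. \textbf{50} (2017), 1383--1446.

\bibitem{bms} T.~D.~Browning, L.~Matthiesen and A.~N.~Skorobogatov,
\emph{Rational points on pencils of conics and quadrics with many
degenerate fibers}, Ann. of Math. \textbf{180} (2014), 381--402.

\bibitem{davenport} H.~Davenport, \emph{Multiplicative number theory},
2nd ed., Springer, 1980.

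\bibitem{fh} N.~Frantzikinakis and B.~Host, \emph{Higher order Fourier
analysis of multiplicative functions and applications}, J. Amer. Math.
Soc. \textbf{30} (2017), 67--157.

\bibitem{fhk} N.~Frantzikinakis, B.~Host and B.~Kra, \emph{The polynomial
multidimensional Szemer\'edi theorem along shifted primes}, Israel J.
Math. \textbf{194} (2013), 331--348.

\bibitem{gt-linear} B.~Green and T.~Tao, \emph{Linear equations in primes},
Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{gt-orbits} B.~Green and T.~Tao, \emph{The quantitative behaviour
of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012),
465--540.

\bibitem{gtz} B.~Green, T.~Tao and T.~Ziegler, \emph{An inverse theorem for
the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012),
1231--1372.

\bibitem{hb} D.~R.~Heath-Brown, \emph{Linear relations amongst sums of two
squares}, Number theory and algebraic geometry, London Math. Soc. Lecture
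Note Ser. \textbf{303}, Cambridge Univ. Press, 2003, 133--176.

\bibitem{katai} I.~K\'atai, \emph{A remark on a theorem of H.~Daboussi},
Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem{landau} E.~Landau, \emph{\"Uber Ideale und Primideale in
Idealklassen}, Math. Z. \textbf{2} (1918), 52--154.

\bibitem{mstt} K.~Matom\"aki, X.~Shao, T.~Tao and J.~Ter\"av\"ainen,
\emph{Higher uniformity of arithmetic functions in short intervals I. All
intervals}, Forum Math. Pi \textbf{11} (2023), e29.

\bibitem{m-definite} L.~Matthiesen, \emph{Linear correlations amongst
numbers represented by positive definite binary quadratic forms}, Acta
Arith. \textbf{154} (2012), 235--306.

\bibitem{m-indefinite} L.~Matthiesen, \emph{Correlations of representation
functions of binary quadratic forms}, Acta Arith. \textbf{158} (2013),
245--252.

\bibitem{m-mult} L.~Matthiesen, \emph{Linear correlations of multiplicative
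functions}, Proc. Lond. Math. Soc. \textbf{121} (2020), 372--425.

\bibitem{peluse} S.~Peluse, \emph{On the polynomial Szemer\'edi theorem in
finite fields}, Duke Math. J. \textbf{168} (2019), 749--774.

\bibitem{pp} S.~Peluse and S.~Prendiville, \emph{Quantitative bounds in the
nonlinear Roth theorem}, arXiv:1903.02592.

\bibitem{teravainen} J.~Ter\"av\"ainen, \emph{Pointwise convergence of
ergodic averages with M\"obius weight}, arXiv:2401.03174.

\bibitem{vaughan} R.~C.~Vaughan, \emph{The Hardy--Littlewood method},
2nd ed., Cambridge Univ. Press, 1997.

\end{thebibliography}

\end{document}
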